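\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\lp}{\mathrm{LP}}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Tscr}{\mathcal{T}}

\title{Four thirds for tours and $s$-$t$-tours in graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given a connected graph and two vertices $s$ and $t$, we compute in polynomial time an $s$-$t$-tour with at most $\frac43\lp+\frac13\dist(s,t)$ edges, where $\lp$ is the value of the classical relaxation. For $s=t$ this is a $\frac43$-approximation algorithm for the graph TSP, and it shows that the integrality ratio of this problem is exactly $\frac43$. By a known reduction, the $s$-$t$-path graph TSP has a $(\frac43+\varepsilon)$-approximation algorithm for every $\varepsilon>0$. The best previous ratio was $\frac{89}{64}+\varepsilon$. Our bound also confirms a conjecture of Traub and Vygen on the integrality ratio as a function of $\dist(s,t)$. The proof combines removable pairings with a half-integral 2-matching.
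\end{abstract}

\section{Introduction}

The classical linear programming relaxation of the metric traveling salesman problem is conjectured to have integrality ratio $\frac43$. The best approximation ratio for general metrics is only slightly below $\frac32$ (Karlin, Klein and Oveis Gharan [2021]). The examples behind the conjecture are unweighted graphs, and for this case, the graph TSP, more is known. Oveis Gharan, Saberi and Singh [2011] went below $\frac32$, M\"omke and Svensson [2016] obtained $1.461$, Mucha [2014] obtained $\frac{13}{9}$, and Seb\H{o} and Vygen [2014] obtained $\frac75$. Very recently, Gupta, Sohrabi and Tun\c{c}el [2026] reached $\frac{89}{64}\approx1.3906$.

In the $s$-$t$-path graph TSP we are given a connected graph $G$ and vertices $s$ and $t$, and we look for a shortest walk from $s$ to $t$ that visits every vertex. The graph TSP is the case $s=t$. Seb\H{o} and Vygen [2014] gave a $\frac32$-approximation algorithm for the path version, and Traub and Vygen [2018] improved the ratio to $1.497$. Traub, Vygen and Zenklusen [2022] then proved that every approximation ratio for the graph TSP carries over to the path version, up to an arbitrarily small loss $\varepsilon$. So the best ratio known so far is $\frac{89}{64}+\varepsilon$.

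In this paper we obtain $\frac43+\varepsilon$. We do so by computing an $s$-$t$-tour with at most
\[ \tfrac43\,\lp+\tfrac13\,\dist(s,t) \]
edges. For $s=t$ this proves the $\frac43$ conjecture for the graph TSP. For general $s$ and $t$ it matches a lower bound of Traub and Vygen [2018], which they conjectured to be tight.

\subsection{Preliminaries on tours}\label{sec:prelim}

A multi-set of edges is a \emph{$T$-join} if $T$ is its set of odd-degree vertices. An \emph{$s$-$t$-tour} is a $(\{s\}\triangle\{t\})$-join that connects all vertices. If $s=t$ we simply call it a \emph{tour}. The minimum size $\opt$ of an $s$-$t$-tour is at least
\[
\lp:=\min\bigl\{x(E(G)) : x\ge0,\ x(\delta(U))\ge r(U)\ \ (\emptyset\ne U\subsetneq V(G))\bigr\},
\]
where $r(U)=1$ if $U$ separates $s$ from $t$, and $r(U)=2$ otherwise.

By \emph{2-connected} we mean 2-vertex-connected; we include two vertices joined by parallel edges. A 2-edge-connected graph of maximum degree at most three is 2-connected.

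In Sections \ref{sec:cheap} to \ref{sec:tours} we assume that $G$ is simple and 2-connected and that $st$ is an edge of $G$. The general case is reduced to this one in Section \ref{sec:conclusion}. We write $W:=V(G)\setminus\{s,t\}$ and
\[ \lp_0:=\min\bigl\{x(E(G)) : x\ge0,\ x(\delta(U))\ge2\ \ (\emptyset\ne U\subseteq W)\bigr\}. \]
This is the LP value of the graph TSP in $G/\{s,t\}$.

\subsection{Preliminaries on even subgraphs and orderings}

Every random object in this paper is an explicit list of polynomially many outcomes with rational probabilities. Hence our algorithms are deterministic. An \emph{even subgraph} is a set of edges in which all degrees are even. A random even subgraph is \emph{balanced} if it contains each edge with probability $\frac23$.

\begin{lemma}[cf.\ M\"omke and Svensson {[2016]}, Traub and Vygen {[2018]}]\label{lem:even}
In every 2-edge-connected multigraph we can compute a balanced random even subgraph in polynomial time. Every balanced random even subgraph contains exactly two edges of each 3-edge cut.
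\end{lemma}
\begin{proof}
By Edmonds and Johnson [1973], the convex hull of the even subgraphs consists of the vectors $x\in[0,1]^E$ with
$\sum_{e\in D}(1-x_e)+\sum_{e\in\delta(U)\setminus D}x_e\ge1$
for all $U$ and all $D\subseteq\delta(U)$ of odd size. Let all entries of $x$ be $\frac23$. Then each summand is at least $\frac13$, and for a 2-edge cut the sum is $\frac13+\frac23$. So $x$ is a convex combination of even subgraphs, which can be computed (Gr\"otschel, Lov\'asz and Schrijver [1981]). An even subgraph has zero or two edges in a 3-edge cut, and the expected number is two.
\end{proof}

\begin{lemma}[Lempel, Even and Cederbaum {[1967]}]\label{lem:order}
Let $o\ne c$ be vertices of a 2-connected multigraph. In polynomial time we can order the vertices, with $o$ first and $c$ last, such that every other vertex has an earlier and a later neighbor.
\end{lemma}

The edges from a vertex to earlier vertices are its \emph{back edges}.

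\subsection{Outline of the removable-pairing method}

Let $F$ be a balanced random even subgraph of a 2-edge-connected spanning subgraph. If we take the edges of $F$ once and all other edges twice, we obtain a tour, and each edge costs $\frac43$ in expectation. M\"omke and Svensson [2016] declare some edges \emph{removable}. Such an edge is omitted instead of doubled, so it costs only $\frac23$. Two removable edges at a common vertex can be made a \emph{removable pair}: we split them off to a new vertex of degree three, and then at most one of them is omitted.

If each vertex is joined to earlier vertices by one ordinary edge or by one removable pair, we pay $\frac43$ per vertex. However, splitting off a pair requires a third edge at its vertex. In the ear-decompositions of Seb\H{o} and Vygen [2014], this causes a loss of $\frac23$ for each ear to which no later ear is attached.

\subsection{Summary of new techniques and structure of the paper}

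Our idea is to make sure that every such ear contains something that pays for the loss. This is either a vertex at which a 2-matching has a deficit, and which the LP pays for, or a subgraph that can be visited at a discount. Section \ref{sec:cheap} provides such subgraphs.

In Section \ref{sec:frame} we turn a half-integral 2-matching into a subcubic graph that we call a frame. In Section \ref{sec:routes} we cover the frame by routes. These play the role of ears, and each has an anchor that pays for it. In Section \ref{sec:tours} we construct the tour, and Section \ref{sec:conclusion} contains the main theorems.

Some further ingredients have precedents. Random 2-factors with few circuits were used for cubic graphs by Boyd, Sitters, van der Ster and Stougie [2014] and by Dvo\v{r}\'ak, Kr\'al' and Mohar [2017]. Half-integral 2-matchings were rounded by Schalekamp, Williamson and van Zuylen [2014]. Starting from a 2-matching, simplifying 2-vertex cuts, and avoiding triangles are known from work on 2-edge-connected spanning subgraphs (Hunkenschr\"oder, Vempala and Vetta [2019], Kobayashi and Noguchi [2023]).

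\section{Cheap sets}\label{sec:cheap}

The regular budget for connecting a vertex set $X$ is $\frac43(|X|-1)$. In this section we find sets on which we save $\frac23$.

\begin{definition}
Let $X\subseteq V(G)$, and let $u,v\in X$ be distinct. We call $X$ \emph{cheap} with ends $u$ and $v$ if we have a tour $F_0$ and a $u$-$v$-tour $F_1$ in $G[X]$ with
$\frac13|F_0|+\frac23|F_1|\le\frac43|X|-2$.
\end{definition}

Call a 2-edge-connected cubic multigraph \emph{good} if it is not bipartite, or if it is 3-edge-connected and has at least four vertices. In a cubic multigraph, a balanced random even subgraph $F$ is always a 2-factor. Let $c(F)$ denote its number of circuits.

\begin{lemma}\label{lem:cubic}
In a good cubic multigraph $Z$ with $\nu$ vertices we can compute, in polynomial time, a balanced random 2-factor $F$ with $\Ex[c(F)]\le\frac{\nu+2}{6}$.
\end{lemma}
\begin{proof}
We first show that every balanced $F$ in every 2-edge-connected cubic multigraph satisfies
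\begin{equation}\label{eq:basic}
\Ex[c(F)]\le\tfrac{\nu+4}{6}.
\end{equation}
Order the vertices by Lemma \ref{lem:order}, and let $N$ be the number of vertices with exactly one back edge. Counting edges gives $\frac32\nu=2(\nu-2)-N+3$, so $N=\frac\nu2-1$. Consider a circuit of $F$ that avoids the first vertex. Its earliest vertex has exactly one back edge, and this edge is not in $F$. Hence $\Ex[c(F)]\le1+\frac N3$, which is \eqref{eq:basic}.

Now let $Z$ be 3-edge-connected with $\nu\ge4$. Then $Z$ is simple. Let $P$ be a shortest circuit, of length $k$. It has no chord. If $k\le5$, then $Z-V(P)$ is connected, because each of its components sends at least three edges to $P$. Let $q(P)$ be the probability that $E(P)\subseteq F$. The number of circuits of $F$ that meet $P$ is one in this event, and at most $|E(P)\setminus F|$ otherwise. So its expectation is at most $\frac k3+q(P)$.

\medskip\noindent\textbf{Case 1:} $k\le4$.

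Order the 2-connected graph $Z/V(P)$, beginning with $P$. Now $\frac32\nu-k=2(\nu-k)-N+1$, so $N=\frac\nu2-k+1$. Counting the circuits that avoid $P$ as above gives $\Ex[c(F)]\le\frac{\nu+2}6+q(P)$. If $k=3$, then $q(P)=0$ by Lemma \ref{lem:even}.

For $k=4$ we construct a balanced $F$ with $q(P)=0$. Let $P=v_1v_2v_3v_4$, and let $e_i$ be the third edge at $v_i$, with indices modulo four. Replace $P$ by an edge $zz'$, attaching $e_1,e_3$ to $z$ and $e_2,e_4$ to $z'$. The result is 2-edge-connected because $Z-V(P)$ is connected. Take a balanced $F'$ in it.

If $zz'\in F'$, then $F'$ contains exactly two of the four edges, say $e_i$ and $e_{i+1}$, and we replace $zz'$ by $E(P)\setminus\{v_iv_{i+1}\}$. Let $p_i$ be the probability of this event. If $zz'\notin F'$, then $F'$ contains all four edges. Hence $p_{i-1}+p_i=\frac13$ for all $i$. We divide the event $zz'\notin F'$ into parts of probability $p_1$ and $p_2$. In the first we add $v_1v_2$ and $v_3v_4$, and in the second we add $v_2v_3$ and $v_4v_1$. Then each edge of $P$ is missing with probability $p_1+p_2=\frac13$, and $q(P)=0$.

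\medskip\noindent\textbf{Case 2:} $k\ge5$.

If $Z$ has no two disjoint 5-circuits, then $c(F)\le\frac{\nu+1}6$ for every 2-factor. Otherwise let $P$ and $P'$ be disjoint 5-circuits, and let $F$ be balanced. The number $|\delta(V(P))\setminus F|$ is odd and has expectation $\frac53$. So $1+4q(P)\le\frac53$, that is, $q(P)\le\frac16$. The same holds for $P'$.

Contract $P$ and $P'$, and order the resulting 2-connected graph with $P$ first and $P'$ last. Then $\frac32\nu-15=2(\nu-10)-N$, so $N=\frac\nu2-5$. Every circuit other than $P'$ that avoids $P$ has its earliest vertex outside $P'$. Therefore
\[ \Ex[c(F)]\le\tfrac53+q(P)+\tfrac N3+q(P')\le\tfrac{\nu+2}6 . \]

Finally, let $Z$ be non-bipartite with a 2-edge cut. On each side of the cut, join the two endpoints of the cut edges by a new edge. This yields smaller 2-edge-connected cubic multigraphs $Z_1$ and $Z_2$, with $\nu_1+\nu_2=\nu$ vertices. If both were bipartite, $Z$ would be bipartite. So let $Z_1$ be non-bipartite. Apply induction to $Z_1$ and \eqref{eq:basic} to $Z_2$. Couple the two 2-factors so that they contain both new edges or neither; the numbers of outcomes at most add up. Together they form a balanced random 2-factor of $Z$, and two circuits merge with probability $\frac23$. Thus $\Ex[c(F)]\le\frac{\nu_1+2}6+\frac{\nu_2+4}6-\frac23=\frac{\nu+2}6$.
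\end{proof}

\begin{theorem}\label{thm:cheap}
A set $X$ is cheap with ends $u$ and $v$, and $F_0$ and $F_1$ can be computed in polynomial time, if we are given one of the following:
\begin{itemize}
\item[\rm(a)] a Hamiltonian $u$-$v$-path and a circuit of length at least four in $G[X]$;
\item[\rm(b)] a Hamiltonian circuit in $G[X]$, and an edge between the interiors of its two $u$-$v$-paths;
\item[\rm(c)] a 2-connected subcubic graph $Y$ with a vertex $o$ of degree two whose neighbors are $u$ and $v$, such that $Y-o$ is a spanning subgraph of $G[X]$ and suppressing all vertices of degree two in $Y$ yields a good cubic multigraph.
\end{itemize}
\end{theorem}
\begin{proof}
(a) Let $F_1$ be the path. For $F_0$, take the circuit and attach the other vertices by doubled edges. Then $|F_1|=|X|-1$ and $|F_0|\le2|X|-4$.

(b) Let $F_0$ be the circuit and $xy$ the edge. The vertices $u,x,v,y$ divide the circuit into four segments. Take $xy$ and two opposite segments once; they form a $u$-$v$-path. Double the other two segments and delete one pair of parallel edges from each. The two ways of doing this have average size $\frac32|X|-3$. Let $F_1$ be the better one.

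(c) Let $Y$ have $n$ vertices, $\nu$ of them of degree three. Lemma \ref{lem:cubic} yields a balanced $F$ in $Y$ with $c$ circuits and $i$ isolated vertices, where $\Ex[c]\le\frac{\nu+2}6$ and $\Ex[i]=\frac{n-\nu}3$. Note that $|F|=n-i$. Delete $o$, and join the components by doubled edges of the connected graph $Y-o$.

With probability $\frac23$, the vertex $o$ was on a circuit, and we get a $u$-$v$-tour with $(n-i-2)+2(c+i-1)$ edges. Otherwise we get a tour with $(n-i)+2(c+i-2)$ edges. Both numbers equal $n+i+2c-4$, whose expectation is at most $\frac43n-\frac{10}3=\frac43|X|-2$. Take the best outcome of each kind.
\end{proof}

\section{Computing the initial frame}\label{sec:frame}

\subsection{Threads and split circuits}

A \emph{thread} is a path in $G[W]$ with at least one internal vertex whose internal vertices have degree two in $G$ and whose endpoints have degree at least three. Distinct threads are edge-disjoint. Threads with the same endpoints are \emph{parallel}. In each class of parallel threads we call all but one \emph{surplus}.

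A circuit in $G[W]$ is \emph{split} if it consists of two $a$-$b$-paths whose interiors are the vertex sets of two connected components of $G-\{a,b\}$. We cannot save on such circuits. The next lemma lets us turn their two paths into threads, and we will keep surplus threads out of all circuits.

\begin{lemma}\label{lem:split}
Let $P$ be one of the two $a$-$b$-paths of a split circuit, and let $A$ be its interior. Delete all edges incident to $A$ that are not in $P$. Then $G$ remains 2-connected, and $\lp_0$ does not increase.
\end{lemma}
\begin{proof}
The new graph is a subdivision of $G-A$ plus an edge $ab$, which is 2-connected.

Let $x$ be an optimum LP solution in $G_0:=G/\{s,t\}$, and let $\lambda:=\frac12x(\delta(A))\ge1$. The edges incident to $A$ have total value at least $|A|+\lambda$. Every $a$-$b$-cut of $G_0-A$ has value at least $2-\lambda$, because $A$ can be added to either side. At most one of these cuts has value less than one. Otherwise the symmetric difference of two shores containing $a$ would avoid $a$ and $b$ and define a cut of $G_0$ of value less than two.

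Give value one to the $|A|+1$ edges of $P$. If the exceptional cut exists, add $\lambda-1$ to one of its edges; it has an edge since $G_0-A$ is connected. This solution is feasible in the new graph and costs no more than $x$.
\end{proof}

\subsection{Frames}

\begin{definition}
A \emph{frame} is a simple graph $M$ of maximum degree at most three, together with node-disjoint odd circuits in $M$, called \emph{rings}, such that the following hold.
\begin{itemize}
\item[\rm(F1)] The nodes of $M$ partition $W$ into single vertices and \emph{double nodes} $\{b,c\}$. The nodes of degree three are exactly the nodes on rings. The third edge at such a node is its \emph{spoke}.
\item[\rm(F2)] Every double node $\{b,c\}$ is on a ring. One of its ring edges ends in $b$ and the other in $c$. Its spoke leads to a single vertex $a$ such that $abc$ is a triangle of $G$. Apart from these spokes, every edge of $M$ is an edge of $G$ between the two nodes.
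\item[\rm(F3)] Every triangle of $M$ on three single vertices contains at least two ring edges.
\end{itemize}
\end{definition}

To \emph{realize} a subgraph of $M$ in $G$, replace each double node $\{b,c\}$ by the edge $bc$, and its spoke, if present, by $ab$ or $ac$. If exactly one of its ring edges is present, say the one at $b$, we take $ac$. Otherwise the choice is free. A realization of a 2-connected subgraph is a subdivision of it.

A \emph{cell} is a maximal 2-connected subgraph of $M$. Cells are node-disjoint, and each ring lies in a cell. A cell without a ring is \emph{plain}. By (F1) and (F3), a plain cell is a circuit of at least four single vertices and is a connected component of $M$. A node in no cell is a single vertex of degree at most two, and we call it \emph{free}.

We \emph{break} a ring at a vertex $x$ in one of its nodes as follows. Keep only the ring edges that form the perfect matching of the other nodes of the ring. Then realize the double nodes of the ring; if $x$ is in a double node, attach the spoke to the other vertex. Now $x$ has degree one, and all other vertices of the ring have degree two.

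The result is a frame with one ring fewer, and free vertices remain free. To check (F3), note that a circuit through a former double node has at least four vertices, and that no two adjacent edges of the broken ring survive.

\begin{theorem}\label{thm:frame}
In polynomial time we can compute a frame $M$ in which all internal vertices of surplus threads are free and
\[ \mu\le2(\lp_0-|W|). \]
Here $\mu$ is the number of surplus threads plus the number of vertices of degree at most one in $M$ that are not internal to a surplus thread.
\end{theorem}
\begin{proof}
\textbf{A fractional 2-matching.} By the parsimonious property (Goemans and Bertsimas [1993]), the LP value of the graph TSP in a connected graph with $n\ge3$ vertices is the minimum of $\sum_{\{u,v\}}\dist(u,v)z_{uv}$. The minimum is over all $z\ge0$ on the complete graph that have degree two at each vertex and value at most $|U|-1$ inside each nonempty proper vertex subset $U$.

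Apply this to $G/\{s,t\}$, where $n=|W|+1$. The total value of $z$ is $n$. Of this, at most $\lp_0-n$ is on non-edges, and two is at the contracted vertex. So the restriction $y$ of $z$ to $G[W]$ has total value at least $2|W|-\lp_0$. (If $|W|\le1$, take $y=0$.)

Consider a class of parallel threads $P_1,\dots,P_m$ with $m\ge2$ and endpoints $a,b$, where $P_1$ is not surplus. Call their edges at $a$ or $b$ \emph{outer} and the other $k$ edges \emph{inner}. Let $\alpha$ be the value of the outer edges at $a$, plus $y_{ab}$ if this edge exists. Let $\beta$ be the value of the outer edges at $b$. Then $\alpha,\beta\le2$. The threads and $ab$ span $k+m+2$ vertices, so their value is at most $k+\min\{\alpha+\beta,m+1\}$.

We redistribute this value. Each inner edge gets one. At $a$, the thread $P_1$ gets $\min\{\alpha,1\}$ and $P_2$ gets the rest of $\alpha$. At $b$, the thread $P_1$ gets $\min\{\beta,1\}$ and $P_m$ gets the rest of $\beta$. The other outer edges and $ab$ get zero. If $m=2$ and the outer edges of $P_2$ sum to more than one, we lower this sum to one, which leaves the value $k+3$. In no case does the total value decrease.

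Do this for all classes with $m\ge2$, and let $G'$ result from $G[W]$ by deleting their edges $ab$. No triangle of $G'$ contains an edge of these threads. Hence $y$ satisfies the following constraints in $G'$:
\begin{equation}\label{eq:poly}
\begin{gathered}
0\le y\le1,\qquad y(\delta(v))\le2\ \ (v\in W),\\
\text{on each surplus thread, each inner edge has value $1$}\\
\text{and the two outer edges have total value at most $1$.}
\end{gathered}
\end{equation}
Moreover, each triangle has value at most two.

\medskip\noindent\textbf{Fixing triangles.} We maintain a family $\Tscr$ of vertex-disjoint triangles of $G'$, initially empty. Compute an extreme point $y$ of maximum total value subject to \eqref{eq:poly} and two further conditions: each triangle in $\Tscr$ has value exactly two, and each triangle disjoint from all of these has value at most two. If one of the latter has value two, add it to $\Tscr$ and repeat. The previous $y$ stays feasible. So the final $y$ satisfies
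\begin{equation}\label{eq:deficit}
\sum_{v\in W}\bigl(2-y(\delta(v))\bigr)\le2(\lp_0-|W|),
\end{equation}
and it is an extreme point of the polytope given by \eqref{eq:poly} and the equations for $\Tscr$ alone.

We describe this polytope in an auxiliary graph. Contract the interior of each surplus thread to a \emph{thread node}. Replace each triangle $abc\in\Tscr$ by a star with a new center $w$, and put $y_{wa}:=1-y_{bc}$, and likewise for $b$ and $c$. Then $y_{ab}+y_{ac}=1+y_{wa}$. So the constraints become $0\le y\le1$ together with degree bounds. The bound is one at thread nodes and at all four vertices of each star, with equality at the center. It is two elsewhere.

The fractional edges of an extreme point of such a system have value $\frac12$ and form disjoint odd circuits on vertices whose bound is tight (cf.\ Balinski [1965]). Indeed, a component of fractional edges has no more edges than tight vertices, and each tight vertex in it has at least two fractional edges. So it is a circuit of tight vertices, and an even circuit would allow a perturbation.

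If one of these circuits contains a thread node, choose such a node and round the circuit to the perfect matching of its other vertices. This changes only the degree of the chosen node. Now each surplus thread has an outer edge of value zero.

\medskip\noindent\textbf{The frame.} We build $M$ from the edges of positive value. If the center $w$ of a triangle $abc\in\Tscr$ is on no fractional circuit, then $y$ is a path of length two on this triangle, and we take this path. Otherwise a fractional circuit passes through $b,w,c$, say, and $y_{wa}=0$. Then we shrink these three vertices to the double node $\{b,c\}$ and join it to $a$ by a spoke. Finally we expand the thread nodes.

The fractional circuits remain odd and become the rings. The graph $M$ is simple, because $ab$, $ac$ and $bc$ are not edges of the auxiliary graph. The degree bounds give (F1), and (F2) holds by construction.

For (F3), consider a triangle of $M$ on single vertices. If it is disjoint from the triangles in $\Tscr$, its value before rounding was less than two. Then all its edges had value $\frac12$, and it is a ring. If it meets a triangle in $\Tscr$ in exactly one vertex, its two edges at that vertex have total value at most one, so they are ring edges. It cannot meet a triangle in $\Tscr$ in two vertices. In that case it would contain the middle vertex of the path of length two, and hence both ends of the path, which are not adjacent in $M$.

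The internal vertices of each surplus thread are free, and they contribute at least one to \eqref{eq:deficit}. So does every other vertex of degree at most one in $M$.
\end{proof}

\section{Covering the frame by routes}\label{sec:routes}

Take a frame $M$ as in Theorem \ref{thm:frame}, and \emph{mark} its vertices of degree at most one. Starting from $B=\{s,t\}$, we enlarge a set $B$ in steps until $B=V(G)$. On the way we may break rings outside $B$, but we never add marks.

A \emph{piece} is a connected component of $M-B$. Between the steps we maintain:
\begin{itemize}
\item[(I1)] $B\cap W$ is a union of cells and free vertices.
\item[(I2)] Each piece is joined to $B$ by at most one edge of $M$, called its \emph{stem}.
\item[(I3)] Every vertex outside $B$ that has degree at most one in $M$ is marked.
\end{itemize}
Hence, between the steps, each piece contains a cell or a marked vertex. If a stem is the spoke of a double node in $B$, we fix one of its two realizations.

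\subsection{Routes and anchors}

Let $K$ be a connected component of $G-B$, and let $B$ be partitioned into sets $S$ and $T$ that both contain neighbors of $K$.

\begin{definition}
A \emph{route} is a sequence $e_0,P_1,e_1,\dots,P_m,e_m$ with $m\ge1$ such that:
\begin{itemize}
\item[\rm(R1)] $P_1,\dots,P_m$ are distinct pieces in $K$, and $e_j$ is an edge of $G$ between $P_j$ and $P_{j+1}$, where $P_0:=S$ and $P_{m+1}:=T$.
\item[\rm(R2)] If one of these pieces has a stem, this stem is $e_0$ or $e_m$.
\item[\rm(R3)] Every unmarked vertex outside $B$ of degree at most one in $M$ is an endpoint of some $e_j$.
\end{itemize}
The route is \emph{clean} if no $e_j$ other than a stem ends on a ring outside $B$.
\end{definition}

Given a clean route, a \emph{step} does the following. Contracting the cells of $P_j$ yields a tree. Take the path in this tree between the ends of $e_{j-1}$ and $e_j$. The cells and free vertices on these paths are the \emph{members} of the step. The edges of these paths and $e_0,\dots,e_m$ are its \emph{links}. So members and links form a chain from $S$ to $T$. The step replaces $B$ by the union $B'$ of $B$ and all members.

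By (R2) and (R3), this maintains (I1)--(I3). Also by (R2), every edge of $M$ that leaves a member cell becomes a link in this or a later step.

The \emph{terminals} of a member cell are the nodes where its two links end. As the route is clean, each terminal is a single vertex on no ring, or a ring node whose spoke is that link. In both cases it has degree two in the cell. The cell is \emph{traversed} if its terminals are distinct. Otherwise it is \emph{touched}, and its terminal is a single vertex on no ring, called its \emph{contact}.

\begin{definition}
An \emph{anchor} of a step is one of the following:
\begin{itemize}
\item[\rm(A1)] a marked member;
\item[\rm(A2)] a free member with a neighbor outside $B'$;
\item[\rm(A3)] a path of consecutive free members, without neighbors outside $B'$, whose vertex set is cheap with the endpoints of the path as ends;
\item[\rm(A4)] a traversed cell that contains a ring;
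\end{itemize}
or a traversed plain cell $C$ with terminals $a$ and $b$ for which one of the following holds:
\begin{itemize}
\item[\rm(A5)] some $c\in V(C)\setminus\{a,b\}$ has a neighbor outside $B'$;
\item[\rm(A6)] there is no such $c$, and a component $K'$ of $G-B'$ has neighbors both in and outside $C$;
\item[\rm(A7)] $C$ has no neighbor outside $B'$, and an edge $h$ joins $V(C)\setminus\{a,b\}$ to $B'\setminus V(C)$;
\item[\rm(A8)] no vertex of $V(C)\setminus\{a,b\}$ has a neighbor outside $C$.
\end{itemize}
Neighbors are taken in $G$. In {\rm(A7)} we fix $h$ and call it an \emph{extra edge}.
\end{definition}

\begin{lemma}\label{lem:piece}
Let $P$ be a piece on a clean route that contains a cell or a marked vertex. If there is no anchor of type {\rm(A1)}, {\rm(A2)} or {\rm(A4)}, then $P$ has no stem and contains only one member, which is a plain or touched cell.
\end{lemma}
\begin{proof}
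Suppose that a link of a member cell is an edge of $M$. Then this link is a spoke, so the cell contains a ring and is traversed. This gives (A4).

Suppose that $P$ contains a free member. Walk from it in $P$ to a nearest cell or marked vertex. If the walk leaves $B'$, we have (A2). Otherwise it reaches a marked member, or it enters a member cell along a link. This gives (A1) or (A4).

So all members in $P$ are cells, and none of their links is an edge of $M$. The claim follows.
\end{proof}

\subsection{Finding a route with an anchor}

\begin{lemma}\label{lem:route}
Given $K$, $S$ and $T$, we can break some rings in $K$ and find a clean route with an anchor in polynomial time.
\end{lemma}
\begin{proof}
Take $K$, add $S$ and $T$ as two contracted vertices, and join these by an edge. This graph is 2-connected, so any two of its edges lie on a common circuit. Hence $G$ has a path $R$ from $S$ to $T$ with nonempty interior in $K$. If some piece in $K$ has more than one vertex, we choose $R$ so that it contains an edge of $G$ inside this piece.

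Take the last vertex of $R$ that is in $S$ or in a piece whose stem ends in $S$. Then take the first later vertex that is in $T$ or in a piece whose stem ends in $T$. Keep the subpath between them, and add the stems of the pieces in which it begins or ends, if any. Going along it, whenever we enter a piece, we jump to the last vertex in that piece. This yields a route.

If $R$ meets a piece with a stem, so does the route. Otherwise, the first piece that has two vertices on $R$, if there is one, is entered and left at different vertices. Thus
\begin{equation}\label{eq:start}
\parbox{0.85\textwidth}{$K$ contains no cell, or some piece on the route has a stem or is entered and left at different vertices.}
\end{equation}

Next we make the route clean. Suppose that an edge of the route other than a stem ends at a vertex $x$ on a ring in $P_j$. Break this ring at $x$. Then $P_j$ may fall into several pieces, but its vertex set is still connected in $G$. Replace $P_j$ by a sequence of distinct new pieces, joined by edges of $G$, that leads from the end of $e_{j-1}$ to the end of $e_j$. (If a stem was the spoke of a double node on this ring, we use its realization.) The result is a route: only the first or last new piece can have a stem, and $x$ is the only new vertex of degree one. We repeat this until the route is clean. Assume that there is no anchor of type (A1), (A2) or (A4).

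\medskip\noindent\textbf{Case 1:} At least one ring was broken.

Let the last ring be broken at $x$, in the former piece $P$, and let $P'$ be the new piece containing $x$. Since $x$ is a free member, Lemma \ref{lem:piece} shows that $P'$ contains no cell and no marked vertex. So $P'$ is a path starting at $x$. Its other end is incident to a stem or is an unmarked vertex of degree one. By (R2) and (R3), both route edges at $P$ end in $P'$. Hence $P$ was replaced by $P'$ alone, and all vertices of $P'$ are members.

These vertices have no neighbors outside $B'$, since (A2) fails. Therefore $P'$ contains all vertices of $P$. If $x$ was a single vertex, its two former ring edges lead to two different vertices of $P'$, neither of which is next to $x$ on $P'$. If $x=b$ was in a double node, then $P'$ begins with $b,c,a$, and the former ring edge at $b$ leads to a later vertex. In both cases we get a circuit of length at least four. By Theorem \ref{thm:cheap}(a), $P'$ is an anchor of type (A3).

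\medskip\noindent\textbf{Case 2:} No ring was broken.

Lemma \ref{lem:piece} applies to all pieces on the route. By \eqref{eq:start}, one of them is a traversed plain cell $C$. Let it be entered at $a$ and left at $b$, and suppose that none of (A5)--(A8) holds. As (A5) and (A8) fail, an edge $cv$ joins some $c\in V(C)\setminus\{a,b\}$ to some $v\in B'\setminus V(C)$. As (A7) fails, a component $K'$ of $G-B'$ has a neighbor in $C$. As (A5) and (A6) fail and $G$ is 2-connected, the neighbors of $K'$ are exactly $a$ and $b$.

By symmetry, assume that $v$ is in $S$ or in a member before $C$. Change the route so that it goes from $v$ directly to $c$, dropping the pieces in between. This is again a route. If it is not clean, we make it clean and continue as in Case 1. Otherwise it has no new members, the terminals of $C$ are $c$ and $b$, and $a$ has a neighbor in $K'$. So $C$ is an anchor of type (A5).
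\end{proof}

\begin{theorem}\label{thm:steps}
In polynomial time we can either find an edge that Lemma \ref{lem:split} deletes, or cover $W$ by steps with one anchor each such that:
\begin{itemize}
\item[\rm(a)] After an anchor of type {\rm(A2)} or {\rm(A5)}, the next route starts at the anchor or at $c$, respectively. After an anchor $C$ of type {\rm(A6)}, it starts at a terminal of $C$ and ends outside $C$.
\item[\rm(b)] Each anchor of type {\rm(A8)} is cheap with its terminals as ends.
\item[\rm(c)] At most $\mu$ anchors have type {\rm(A1)}.
\end{itemize}
\end{theorem}
\begin{proof}
Apply Lemma \ref{lem:route} repeatedly, always with $T=B\setminus S$. After (A6), take $K=K'$ and $S=V(C)$. Otherwise let $S$ consist of one vertex of $B$ with a neighbor outside $B$, chosen according to (a), and let $K$ contain this neighbor. As $G$ is 2-connected, $K$ also has a neighbor in $T$.

Consider an anchor $C$ of type (A8). If its terminals are adjacent on $C$, or an edge joins the interiors of its two paths, then Theorem \ref{thm:cheap} gives (b). Otherwise $C$ is split. Its two paths are not both threads, since one of them would be surplus and have free internal vertices. So Lemma \ref{lem:split} deletes an edge.

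If an internal vertex of a surplus thread is a member, both of its edges are links. Hence all internal vertices of this thread are covered in the same step. This implies (c).
\end{proof}

\section{From routes to tours}\label{sec:tours}

In this section we prove the following.

\begin{theorem}\label{thm:random}
In polynomial time we can compute a random multi-set $R$ of edges of $G-st$ with $\Ex|R|\le\frac43\lp_0$ that connects every vertex to $s$ or $t$. It is an $\{s,t\}$-join with probability $\frac23$ and an $\emptyset$-join otherwise.
\end{theorem}

We apply Theorems \ref{thm:frame} and \ref{thm:steps}. Whenever Lemma \ref{lem:split} deletes edges, we start again with the smaller graph. So we may assume that we have steps as in Theorem \ref{thm:steps}. Only now, when all links and extra edges are known, do we decide how to treat each cell.

\subsection{Preparing the cells}

With each anchor and each other cell we associate a 2-connected subcubic graph $Y$ and a root $o$. For an anchor, $Y$ consists of the anchor and a new vertex $o$, joined to it by the two links of the anchor. Here $o$ stands for the rest of the chain and for $B$. For any other cell, $Y$ is the cell itself, and $o$ is the vertex where its first link ends.

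If a link is the spoke of a double node and does not belong to the graph $Y$ of this node, we fix its realization, unless we have done so before. A vertex of $Y$ other than $o$ is \emph{attached} if it is an endpoint of a link or extra edge that does not belong to $Y$.

\begin{lemma}\label{lem:cells}
Unless $Y$ belongs to an anchor of type {\rm(A1)}, {\rm(A6)} or {\rm(A7)}, we can establish one of the following in polynomial time.
\begin{itemize}
\item[\rm(i)] After deleting at most one ring edge, $Y$ is 2-connected and has a realization in which an attached vertex $c$ has degree two.
\item[\rm(ii)] There is a set $X$ of nodes of $Y-o$ with $|\delta_Y(X)|=2$ whose vertex set is cheap. Its ends are the endpoints of these two edges in $X$, and no other vertex in $X$ is attached.
\item[\rm(iii)] $Y$ is a touched plain cell without attached vertices.
\end{itemize}
\end{lemma}
\begin{proof}
By Theorem \ref{thm:steps}, anchors of type (A2) and (A5) satisfy (i), and anchors of type (A3) and (A8) satisfy (ii). A traversed cell that is not an anchor satisfies (i) because of its second link. A touched plain cell satisfies (i) or (iii).

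It remains to consider a cell with a ring that is touched or is an anchor. Suppose that (i) fails. Then every ring node has degree three in $Y$, since otherwise its spoke is a link outside $Y$. No double node contains an attached vertex, since we could give the spoke to its other vertex. So each attached vertex is a single vertex of degree three in $Y$. If all attached vertices are terminals, let $X$ consist of all nodes other than $o$. As rings are odd, Theorem \ref{thm:cheap}(c) gives (ii).

Otherwise some attached vertex lies on a ring. Every ring edge at an attached vertex belongs to a 2-edge cut of $Y$, since deleting it would otherwise give (i). Such a cut consists of two edges of this ring. Hence we can choose a minimal node set $X$ with $o\notin X$ such that $\delta_Y(X)$ consists of two ring edges. It contains no terminal, because each terminal is $o$ or is joined to $o$ by a link. The two cut edges end at different nodes of $X$, since otherwise the spoke of this node would be a bridge of $Y$.

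Suppose that $X$ contains an attached vertex. One of its ring edges, say $e$, lies inside $X$. Let $\delta_Y(X')$ be a 2-edge cut containing $e$, with $o\notin X'$. Then $X\cap X'$ is a nonempty proper subset of $X$. By submodularity, exactly two edges leave it, and they are ring edges. This contradicts the minimality of $X$.

We show that $X$ is cheap. Contract its complement to one vertex, and suppress all nodes of degree two. This yields a 2-edge-connected cubic multigraph $Z$. If $Z$ is good, Theorem \ref{thm:cheap}(c) applies. This is the case if $X$ contains an entire ring.

Otherwise all ring nodes in $X$ lie on one ring, which becomes a Hamiltonian circuit of $Z$. A 2-edge cut of $Z$ would consist of two edges of this circuit and contradict the minimality of $X$. So $Z$ is 3-edge-connected, and it is good unless it has only two vertices.

In that last case, $X$ consists of two ring nodes, joined by a ring edge and by a path that begins and ends with their spokes. Realizing this path with the two cut edges gives a Hamiltonian path between the ends of $X$. Realizing it with the inner ring edge gives a Hamiltonian circuit, whose length is at least four by (F3). So Theorem \ref{thm:cheap}(a) applies.
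\end{proof}

\subsection{The auxiliary graph}

From now on each $Y$ denotes its realization, chosen as in (i) if that case applies. Let $H$ consist of the edge $st$, all links and extra edges, and these realizations of the cells, with two changes. In case (ii), replace $X$ by a single \emph{virtual edge} between its ends. In case (iii), keep only the contact. No link or extra edge outside $Y$ loses an endpoint by these changes.

We now choose the removable edges.
\begin{itemize}
\item In case (i), order $Y$ from $o$ to $c$ by Lemma \ref{lem:order}. Each vertex other than $o$ has one or two back edges. If it has two, they form a removable pair.
\item In case (ii), order $Y/X$ from $o$ to $X$, and treat the vertices outside $X$ in the same way. One of the two edges in $\delta_Y(X)$ is removable.
\item For an anchor of type (A1), one of its links is removable. For (A6), both links are removable. For (A7), both links and the extra edge are removable.
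\end{itemize}
Each removable pair is at a vertex that has degree at least three in $H$ and is not a contact.

We obtain a graph $\Gamma$ from $H$ as follows. For each removable pair at a vertex $v$, move its two edges to a new vertex $v'$, and add an \emph{auxiliary edge} $vv'$.

Next consider an anchor $C$ of type (A6), with links $f$ at $a$ and $g$ at $b$. Its other vertices have degree two in $H$. Delete them and all edges of $C$. Add new vertices $z$ and $z'$ with auxiliary edges $za$, $zb$ and $zz'$, and move $f$ and $g$ to $z'$. If $a$ or $b$ now has degree one, delete it. By Theorem \ref{thm:steps}(a), at least one of them remains.

\begin{lemma}\label{lem:gamma}
$\Gamma$ is 2-edge-connected.
\end{lemma}
\begin{proof}
Each step adds to $H$ a connected chain between two distinct old vertices, and each $Y$ is 2-connected, also with its virtual edge. So $H$ is 2-edge-connected.

Moreover, $H-v$ is connected for every vertex $v$ that is not a contact. This follows by induction on the steps. If $v$ is old, the new chain is still joined to an old vertex. If $v$ is new, the members before and after its member are still joined to the two ends of the route. The rest of its own member reaches one of its two links, because $Y-v$ is connected and $v$ is not a contact.

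Contracting all auxiliary edges of $\Gamma$ yields $H$ with the anchors of type (A6) contracted. So only an auxiliary edge can be a bridge, and to examine one of them we may contract all others.

For $vv'$, take an edge of the pair and an edge at $v$ outside the pair. Their other endpoints are connected in $H-v$. For $za$, take another edge of $\Gamma$ at $a$. Its other endpoint is connected to $b$ in $H-a$. The edge $zb$ is symmetric. For $zz'$, the next chain leads from $a$ or $b$ to a vertex outside $C$ that was covered no later than $C$. The part of $H$ built up to the step of $C$ stays connected when $C$ is removed, so we can continue to $f$ and thus to $z'$. Hence no auxiliary edge is a bridge.
\end{proof}

\subsection{Counting the edges}

\begin{proof}[Proof of Theorem \ref{thm:random}]
Let $F$ be a balanced random even subgraph of $\Gamma$. By Lemma \ref{lem:even}, $F$ misses at most one edge of each removable pair and at most one link of each anchor of type (A6). For an anchor of type (A7), the two links and the extra edge form a 3-edge cut, so $F$ misses exactly one of them.

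We define $R$ by the following rules.
\begin{itemize}
\item For a virtual edge, take $F_1$ of its cheap set if the edge is in $F$, and $F_0$ otherwise.
\item In case (iii) of Lemma \ref{lem:cells}, take the circuit once.
\item For an anchor $C$ of type (A6) or (A7), let $T_C$ be the set of vertices of $C$ that are incident in $H$ to an odd number of links and extra edges in $F$. It has zero or two elements. Take $C$ once. If $T_C\ne\emptyset$, double a shortest path in $C$ between the two elements, and delete one pair of parallel edges.
\item Take every other edge of $H-st$ once if it is in $F$. If it is not in $F$, omit it if it is removable and take it twice otherwise.
\end{itemize}
These rules preserve parities. So $R$ is an $\{s,t\}$-join if $st\in F$, and an $\emptyset$-join otherwise.

In each case of Lemma \ref{lem:cells}, the edges chosen for $Y$ connect all its vertices to $o$, and their expected number is at most $\frac43(|V(Y)|-1)$. Indeed, in cases (i) and (ii), each vertex other than $o$ and outside $X$ keeps a back edge, and its back edges cost $\frac43$ in total. In case (ii), the set $X$ is connected and keeps a back edge, and it costs at most $\frac43+\frac23+(\frac43|X|-2)=\frac43|X|$, where $|X|$ counts vertices. In case (iii) we use $|V(Y)|\ge4$.

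Each of the remaining anchors is connected by $R$ and keeps one of its links. An anchor of type (A1) costs $\frac43+\frac23$.

For type (A7), let $L$ be the length of $C$. The links and the extra edge end at three distinct vertices of $C$, and $T_C$ is a uniformly random pair of these. Their expected distance on $C$ is at most $\frac L3$. So the cost is at most
\[ 3\cdot\tfrac23+L+\tfrac L3-2=\tfrac43L . \]

For type (A6), we claim that $T_C\ne\emptyset$ with probability at most $\frac23$. If $b$ was deleted from $\Gamma$, then $T_C\ne\emptyset$ if and only if $g\in F$, and similarly for $a$ and $f$. Otherwise $z$ and $z'$ both have degree three. With probability $\frac13$ we have $zz'\notin F$. Then $f$, $g$, $za$ and $zb$ are all in $F$, and so $T_C=\emptyset$. This proves the claim. As $L\ge4$, the cost is at most
\[ 2\cdot\tfrac23+L+\tfrac23\bigl(\tfrac L2-2\bigr)=\tfrac43L . \]

Now consider one step. To each member outside the anchor we assign its link on the side away from the anchor. This link is not removable and costs $\frac43$. So these members are connected to $B$ and cost at most $\frac43$ per vertex. Every vertex of the anchor is connected to them or to $B$. The anchor, with its links and extra edge, also costs at most $\frac43$ per vertex, plus $\frac23$ for type (A1).

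By induction, every vertex is connected to $s$ or $t$. By Theorems \ref{thm:steps}(c) and \ref{thm:frame},
\[ \Ex|R|\le\tfrac43|W|+\tfrac23\mu\le\tfrac43|W|+\tfrac43(\lp_0-|W|)=\tfrac43\lp_0 .\qedhere \]
\end{proof}

\section{Conclusion}\label{sec:conclusion}

We now drop the assumptions of Section \ref{sec:prelim} and obtain our main theorem.

\begin{theorem}\label{thm:main}
Given a connected graph $G$ and $s,t\in V(G)$, we can compute in polynomial time an $s$-$t$-tour with at most $\frac43\lp+\frac13\dist(s,t)$ edges.
\end{theorem}
\begin{proof}
In each block of $G$, take the vertices nearest to $s$ and to $t$ as endpoints. Solutions for the blocks combine to an $s$-$t$-tour. The distances add up to $\dist(s,t)$, and an LP solution restricts to an LP solution in each block. A block that is a single edge is solved at its LP value. So we may assume that $G$ is simple and 2-connected.

If $s\ne t$, add the edge $st$ if it is missing, and apply Theorem \ref{thm:random}. We have $\lp_0\le\lp$. If $R$ is an $\{s,t\}$-join, it connects $s$ to $t$ and is an $s$-$t$-tour. Otherwise, which has probability $\frac13$, we add a shortest $s$-$t$-path of the given graph.

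If $s=t$, add a new vertex $t'$ adjacent to $s$ and to all neighbors of $s$. Apply Theorem \ref{thm:random} to the edge $st'$; again $\lp_0\le\lp$. Identifying $t'$ with $s$ turns $R$ into a tour.

In both cases we return the best outcome.
\end{proof}

Three long internally disjoint paths of equal length between two vertices show that the integrality ratio of the graph TSP is at least $\frac43$. Moreover, Traub, Vygen and Zenklusen [2022] proved the following for all $\alpha>1$ and $\varepsilon>0$: a polynomial-time $\alpha$-approximation algorithm for the graph TSP yields a polynomial-time $(\alpha+\varepsilon)$-approximation algorithm for its path version. Hence Theorem \ref{thm:main} with $s=t$ implies:

\begin{theorem}
The graph TSP has integrality ratio exactly $\frac43$ and a polynomial-time $\frac43$-approximation algorithm. For every fixed $\varepsilon>0$, the $s$-$t$-path graph TSP has a polynomial-time $(\frac43+\varepsilon)$-approximation algorithm.\qed
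\end{theorem}

For $d\in[0,\frac12]$, Traub and Vygen [2018] considered the integrality ratio $\rho(d)$ of 2-connected instances with $\dist(s,t)\le d\,|V(G)|$, in the limit of many vertices. They proved $\rho(d)\ge\frac{4+d}3$ and conjectured equality. Since $\lp\ge|V(G)|-1$, Theorem \ref{thm:main} gives the matching upper bound.

\begin{theorem}
For all $d\in[0,\frac12]$ we have $\rho(d)=\frac{4+d}{3}$.\qed
\end{theorem}

An approximation ratio below $\frac43$ would require a stronger lower bound than the LP, and we leave open whether it can be achieved. Our proof charges edges to vertices, so it does not address the $\frac43$ conjecture for general metrics.

\section*{References}
\small
\begin{list}{}{\leftmargin1.5em\itemindent-1.5em\itemsep0pt}
\item M.\,L. Balinski [1965]: Integer programming: methods, uses, computation. Management Science 12.
\item S. Boyd, R. Sitters, S. van der Ster, L. Stougie [2014]: The traveling salesman problem on cubic and subcubic graphs. Mathematical Programming 144.
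\item Z. Dvo\v{r}\'ak, D. Kr\'al', B. Mohar [2017]: Graphic TSP in cubic graphs. Proceedings of STACS 2017.
\item J. Edmonds, E.\,L. Johnson [1973]: Matching, Euler tours and the Chinese postman. Mathematical Programming 5.
\item M.\,X. Goemans, D.\,J. Bertsimas [1993]: Survivable networks, linear programming relaxations and the parsimonious property. Mathematical Programming 60.
\item M. Gr\"otschel, L. Lov\'asz, A. Schrijver [1981]: The ellipsoid method and its consequences in combinatorial optimization. Combinatorica 1.
\item S. Gupta, M. Sohrabi, L. Tun\c{c}el [2026]: Approximating graphic TSP by $b$-matchings. arXiv:2611.13585.
\item C. Hunkenschr\"oder, S. Vempala, A. Vetta [2019]: A 4/3-approximation algorithm for the minimum 2-edge connected subgraph problem. ACM Transactions on Algorithms 15.
\item A.\,R. Karlin, N. Klein, S. Oveis Gharan [2021]: A (slightly) improved approximation algorithm for metric TSP. Proceedings of STOC 2021.
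\item Y. Kobayashi, T. Noguchi [2023]: An approximation algorithm for two-edge-connected subgraph problem via triangle-free two-edge-cover. Proceedings of ISAAC 2023.
\item A. Lempel, S. Even, I. Cederbaum [1967]: An algorithm for planarity testing of graphs. In: Theory of Graphs (Rome 1966), Gordon and Breach.
\item T. M\"omke, O. Svensson [2016]: Removing and adding edges for the traveling salesman problem. Journal of the ACM 63.
\item M. Mucha [2014]: $\frac{13}{9}$-approximation for graphic TSP. Theory of Computing Systems 55.
\item S. Oveis Gharan, A. Saberi, M. Singh [2011]: A randomized rounding approach to the traveling salesman problem. Proceedings of FOCS 2011.
\item F. Schalekamp, D.\,P. Williamson, A. van Zuylen [2014]: 2-matchings, the traveling salesman problem, and the subtour LP: a proof of the Boyd--Carr conjecture. Mathematics of Operations Research 39.
\item A. Seb\H{o}, J. Vygen [2014]: Shorter tours by nicer ears: 7/5-approximation for the graph-TSP, 3/2 for the path version, and 4/3 for two-edge-connected subgraphs. Combinatorica 34.
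\item V. Traub, J. Vygen [2018]: Beating the integrality ratio for $s$-$t$-tours in graphs. Proceedings of FOCS 2018.
\item V. Traub, J. Vygen, R. Zenklusen [2022]: Reducing Path TSP to TSP. SIAM Journal on Computing 51; arXiv:1907.10376.
\end{list}

\end{document}
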